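\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Gromov-Witten theory of $\mathbb{C}^N/G$ and minimal models]{The orbifold Gromov-Witten theory of $\mathbb{C}^N/G$ and minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\M}{\overline{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\epsilon}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pf}{\noindent\textsc{Proof:} }

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\begin{abstract}
Let $G$ be any finite subgroup of $GL(N,\C)$, and let $Y$ be a projective equivariant resolution of $\C^N/G$ with nef canonical class. We show that the equivariant Gromov-Witten theory of $Y$ is, in all genera, a direct summand of that of $[\C^N/G]$, after analytic continuation along a non-archimedean curve. For a crepant resolution the complement is zero. The result follows from a birational invariance theorem for orbifolds which assumes nothing about discrepancies. The proof exchanges the two ends of a birational cobordism by the monodromy of a square root. An Appendix develops the splitting theory of cohomological field theories that we need.
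\end{abstract}
\maketitle

\section{Introduction}

According to the Crepant Resolution Conjecture \cite{BG,CIT}, analytic continuation should turn the Gromov-Witten theory of a Gorenstein orbifold into that of a crepant resolution. Bryan, Graber and Pandharipande \cite{BGP} proved this in genus 0 for $[\C^2/\mathbb{Z}_3]$ by computing both potentials. It has since been proved for surface singularities of type $A$ \cite{CCIT,Zhou} and type $D$ \cite{Hu,BM}, for toric wall-crossings \cite{CIJ,CI}, and for the Hilbert scheme of the plane \cite{PT}, among other cases. For type $E$, the cohomological form is proved in \cite{LP}.

Most quotient singularities have no crepant resolution. The quotient of $\C^2$ by $\mathbb{Z}_3$ acting with equal characters is already an example. In such cases one expects the theory of the model with the smaller canonical class to be a direct summand of the other. Iritani formulated this expectation and proved it in all genera for toric wall-crossings \cite{Ir1}. In genus 0 it is known for blow-ups and simple GIT flips of smooth varieties \cite{Ir2,GYY}. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} combined the blow-up formula with weak factorization to obtain birational invariants of varieties, and McLean \cite{McL} compared the small quantum products of birational Calabi-Yau manifolds. For orbifolds, even the blow-up formula is listed as open in \cite{Atoms}.

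Our main result removes the hypotheses on the group, the dimension, the genus and the discrepancy. The Gromov-Witten theory of a minimal model is a summand of the theory of every orbifold birational to it.

\subsection{Notation}
Let $T$ be a torus, possibly trivial, and write $H_T^*(pt)=\C[t]$. Fix a normal $T$-variety $Z$, projective over an affine $T$-variety $Z_0$ which some one-parameter subgroup of $T$ contracts to a point. The two main examples are a projective variety, and $\C^N/G$ with $T$ containing the scalars.

A \emph{model} is a smooth, connected, separated Deligne-Mumford stack $\X$ with trivial generic stabilizer, together with a $T$-action and an equivariant map to $Z$, such that the coarse space $|\X|$ is projective over $Z$. Birational maps of models are equivariant and commute with the maps to $Z$. A model is \emph{uniruled over $Z$} if a very general point lies on a rational curve in a fiber of $|\X|\to Z$. It is \emph{minimal} if $K_\X$ is nef over $Z$ and every twisted sector has age at least 1.

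The equivariant orbifold cohomology $H_\X$ is a free $\C[t]$-module. We use complex degrees, set $\deg t=\deg z=1$, and suppress Koszul signs. All $\psi$ classes are those of coarse curves.

\medskip
For a $\C$-algebra $\O$, put $\Oh=\O[[t,\zeta]]$. The variable $\zeta$ will record degree in $Z$. A \emph{theory} over $\O$ is a cohomological field theory $\Omega=(\Omega_{g,n})_{n\geq1}$ on a finitely generated projective $\Oh$-module $H$. The pairing $\eta$ and the classes $\Omega_{g,n}$ have coefficients in $\Oh\otimes_{\C[t]}\C(t)$. We require that $\Omega_{0,n}$ have no denominators once an index is raised with $\eta$, and that the resulting algebra $(H,\star)$ be unital. The unit axiom is not required.

We write $\Omega\simeq\Omega'$ if $\Omega=R\cdot\Omega'$ under Givental's action of a symplectic isomorphism $R(z)\in\operatorname{Hom}(H',H)[[z]]$, recalled in the Appendix. No denominators in $t$ are allowed in $R$ or in $R^{-1}$. For even $v\in H[[z]]$, put
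\[
\Omega[v]_{g,n}(a_1,\dots,a_n)=\sum_{k\geq0}\frac1{k!}\,\pi_{k*}\,\Omega_{g,n+k}\big(a_1,\dots,a_n,v(\psi_{n+1}),\dots,v(\psi_{n+k})\big),
\]
where $\pi_k$ forgets the last $k$ markings. This is a \emph{shift} if $v$ is constant in $z$, and a \emph{translation} if $v(0)=0$.

\medskip
Analytic continuation will take place over the non-archimedean field $\C((\eps))$. The rings
\[
\O_0=\C[w]((\eps))[w^{-1}]\ \subset\ \O_\partial=\C[w^{\pm1}]((\eps))
\]
consist of the analytic functions on the disc $|w|\le1$ with a pole allowed at 0, and on the circle $|w|=1$.

Let $GW^\X_\beta$ denote the equivariant Gromov-Witten classes of $\X$ in degree $\beta$ \cite{AGV}, with $\beta$ taken modulo torsion. A \emph{Gromov-Witten theory of $\X$} is a theory over $\O_\partial$ of the form
\begin{equation}\label{gw}
\Omega^\X_{g,n}=\kappa^{2g-2+n}\Big(\sum_\beta Q^\beta\,GW^\X_\beta\Big)[x][\tau]_{g,n},\qquad
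Q^\beta=\pm\,\eps^{\omega\cdot\beta}w^{D\cdot\beta}\zeta^{h\cdot\beta}.
\end{equation}
Here $\kappa\in\C^*$, the sign is a character of $\beta$, and $\omega$, $D$, $h$ are integral divisor classes, with $\omega$ ample and $h$ pulled back from an ample class on $Z$. The shift $x$ and the translation $\tau$ have coefficients in $\C[w^{\pm1}][[\eps]]$, and modulo $\eps$ all their terms have degree at least 2. The sums converge by the dimension axiom. Thus \eqref{gw} is the ancestor theory of $\X$ along a curve near the large radius limit. It determines all the $GW^\X_\beta$; see Section~\ref{sec:cor}.

Suppose $\X$ is not uniruled over $Z$. At $t=\zeta=0$, the classes which vanish at a general point of $\X$ form an ideal $\mathfrak{p}_\X$ of corank 1 for $\star$. Over an algebraically closed field, every theory is a sum of indecomposable theories which are unique up to equivalence (Proposition~\ref{split}). Exactly one summand of $\Omega^\X$ is not contained in $\mathfrak p_\X$ at $t=\zeta=0$. We call it the \emph{principal summand}.

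\medskip
Let $a,b$ be positive integers, and let $f\in\C((\eps))[w]$ be a non-zero multiple of $w^{2b}+4\eps^a$. Let $B$ be the analytic curve with ring of functions
\begin{equation}\label{curve}
\O_B=\O_0[f^{-1},p]\,/\,(p^2-p-q),\qquad q=\eps^aw^{-2b}.
\end{equation}
In the principal ideal domain $\C[w]((\eps))$, the element $w^{2b}+4\eps^a$ is a square-free non-unit prime to $w$. So $\O_B$ is a domain, and $B$ is connected. Over $|w|=1$ it has two sheets $B_+$ and $B_-$, on which $p\equiv1$ and $p\equiv0$ modulo $\eps$. Both restrictions
\[
\O_B\longrightarrow\O_\partial[f^{-1}]
\]
are injective, since $\O_B$ is a domain finite over $\O_0[f^{-1}]$.

Let $\delta^2=0$. A theory $\Omega$ on $B$ is \emph{flat} if its pull-back along $1+\delta\,w\partial_w$ equals $R\cdot\Omega[\delta v]$, for some $v\in H[[z]]$ and some $R\equiv\Id$ modulo $\delta$. In other words, motion along $B$ only changes the base point and the frame.

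\subsection{Results}

\begin{thm}\label{main}
Let $\X$ and $Y$ be birational models which are not uniruled over $Z$. There are a curve $B$ as in \eqref{curve}, a flat theory $\Omega$ on $B$, and Gromov-Witten theories $\Omega^\X$ of $\X$ and $\Omega^Y$ of $Y$, such that
\[
\Omega^\X\simeq\Omega\oplus\Omega'\quad\text{on }B_+,\qquad\qquad
\Omega^Y\simeq\Omega\oplus\Omega''\quad\text{on }B_-
\]
for some theories $\Omega'$ and $\Omega''$. In both cases $\Omega$ is the principal summand.
\end{thm}

\begin{thm}\label{minimal}
Let $Y$ be a minimal model, and let $\X$ be any model birational to $Y$. Then Theorem~\ref{main} applies, and $\Omega''=0$. Hence the Gromov-Witten theory of $Y$ continues analytically, in all genera, to a direct summand of that of $\X$. If $\X$ is also minimal, then $\Omega'=0$.
\end{thm}

No semisimplicity is assumed. Theorem~\ref{minimal} covers birational morphisms, flips and flops of smooth projective varieties. It also covers projective crepant resolutions of projective Gorenstein orbifolds, with no hard Lefschetz condition. For quotient singularities, it reads as follows.

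\begin{cor}\label{mckay}
Let $G\subset GL(N,\C)$ be finite, and let $T\subset GL(N,\C)$ be a torus which contains the scalars and commutes with $G$. Let $Y\to\C^N/G$ be any projective equivariant resolution. After continuation along $B$:
\begin{enumerate}
\item[(i)] the theories of $[\C^N/G]$ and $Y$ have the same principal summand;
\item[(ii)] if $K_Y$ is nef, the theory of $Y$ is a summand of that of $[\C^N/G]$;
\item[(iii)] if $G\subset SL(N,\C)$ and $Y$ is crepant, the two theories agree.
\end{enumerate}
\end{cor}

The next consequences do not mention continuation.

\begin{cor}\label{conseq}
Let $Y$ be a minimal model birational to $\X$.
\begin{enumerate}
\item[(i)] If all Gromov-Witten classes of $\X$ are tautological in $H^*(\M_{g,n})$, then so are those of $Y$.
\item[(ii)] If $\X=[\C^N/G]$, the big equivariant quantum cohomology of $Y$ is generically semisimple.
\end{enumerate}
\end{cor}

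These results fall short of the full conjecture of \cite{Ir1} in three ways. The continuation is $\eps$-adic, and convergence over $\C$ is not claimed. Gradings and integral structures are not compared. Finally, Theorem~\ref{minimal} assumes that $Y$ is minimal over some base, which is stronger than $K_Y\le K_\X$.

\subsection{DuVal singularities}
In the setting of \cite{BGP}, the $\eps$-adic continuation gives back an equality of complex power series.

\begin{prop}\label{duval}
Let $G\subset SU(2)$ be finite, let $T$ be the scalars, and let $Y$ be the minimal resolution of $\C^2/G$. The genus 0 potentials of $[\C^2/G]$ and $Y$ agree, up to unstable terms, after a linear change of variables and a specialization of the quantum parameters to complex numbers.
\end{prop}

For $G=\mathbb{Z}_3$, this is Theorem~1.3 of \cite{BGP} at $t_1=t_2$, without the explicit constants found there.

\subsection{Sources of the method}
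Birational cobordisms are due to W{\l}odarczyk \cite{Wl}. The idea of comparing two spaces through the equivariant theory of a third, which contains both as fixed divisors, comes from Iritani \cite{Ir2}. The passage from localization to an $R$-matrix is Givental's \cite{Giv}, and was extended to toric bundles in \cite{CGT}. The non-archimedean setting, and the indecomposability forced by a nef canonical class, are taken from \cite{KKPY}. Proposition~\ref{split} is a non-semisimple relative of the uniqueness of the $R$-matrix in Teleman's classification \cite{Tel}.

\section{The cobordism $W$}

We place $\X$ and $Y$ at the two ends of a single smooth stack.

\begin{prop}\label{cob}
Let $\X$ and $Y$ be birational models. There are a common smooth affine open subvariety $U$, and a model $W$ with an action of $\C^*$ over $Z$ commuting with $T$, with the following properties.
\begin{enumerate}
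\item[(i)] $\X$ and $Y$ are components of the fixed locus $W^{\C^*}$. Their normal bundles are line bundles pulled back from the coarse spaces, of weights $1$ and $-1$.
\item[(ii)] $W$ contains $U\times\P^1$ as an invariant open set, with $U\times0\subset\X$ and $U\times\infty\subset Y$.
\end{enumerate}
\end{prop}

\pf
Choose invariant ample Cartier divisors $A_\X$ and $A_Y$ on the coarse spaces. By Sumihiro's theorem, there is a common invariant smooth affine open set $U$ which avoids both divisors and all stacky points. The coarse spaces are $\mathbb{Q}$-factorial, so the complements of $U$ are the supports of invariant effective Cartier divisors $D_\X$ and $D_Y$.

Let $W_\X$ and $W_Y$ be the total spaces of $\O_\X(-D_\X)$ and $\O_Y(-D_Y)$. Over $U$ they have fiber coordinates $s$ and $s'$. Glue them along $U\times\C^*$ by $s'=1/s$, and call the result $W^\circ$.

We claim that $|W^\circ|$ is quasi-projective. After scaling $A_\X$ and $A_Y$, the divisors
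\[
A_\X,\qquad A_\X+D_\X,\qquad A_Y+D_Y,\qquad A_Y
\]
are very ample over $Z_0$. Choose finite-dimensional $T$-stable spaces of sections $V_0,V_1,V_1',V_0'\subset\O(U)$ giving the four embeddings. For $m$ large,
\[
V_0',V_1'\subset H^0\big(A_\X+(m-2)D_\X\big),\qquad V_0,V_1\subset H^0\big(A_Y+(m-2)D_Y\big).
\]
So the linear system $V_0+V_1s+V_1's^{m-1}+V_0's^m$ defines a morphism from $|W^\circ|$ to a projective space over $Z_0$. The preimage of the open set $\{V_0\neq0\}$ is $|W_\X|$, and $|W_\X|$ embeds in it as a closed subscheme. The same holds for $V_0'$ and $|W_Y|$. This proves the claim, and shows that $W^\circ$ is separated.

We compactify $W^\circ$ by the method of \cite{Kr}, keeping track of the torus. Write $W^\circ=[P/GL]$, where $P$ is the frame bundle. Stabilizers act faithfully on tangent spaces, so $P$ is a smooth variety, affine over $|W^\circ|$. Cover $|W^\circ|$ by affine open sets $\{\sigma_i\ne0\}$, where the $\sigma_i$ are semi-invariant sections of a linearized ample bundle. In a high power of that bundle on $P$, choose a finite-dimensional space of sections which is stable under $GL\times T\times\C^*$, contains the corresponding powers of the $\sigma_i$, and generates each ring $\O(P_{\sigma_i})$. It defines a projective completion $\overline P$ with $\overline P_{\sigma_i}=P_{\sigma_i}$. Hence every point of $P$ is $GL$-stable.

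Let $\overline Z$ be an equivariant projective completion of $Z$. Replace $\overline P$ by an equivariant resolution of the closure of the graph of $P\to\overline Z$, and then perform Kirwan's blow-ups \cite{Kir}, after which all semistable points are stable. These operations are equivariant, do not change $P$, and keep $P$ stable. The stack $[\overline P^{s}/GL]$ is now smooth, has projective coarse space, and contains $W^\circ$. Let $W$ be the preimage of $Z$ in it. \qed

\section{The Gromov-Witten theory of $W$}

From now on $\X$ and $Y$ are as in Theorem~\ref{main}. Let $\lambda$ be the equivariant parameter of $\C^*$. Fix an integral ample class $\omega$ on $|W|$, and a positive integer $b$ for which $b\,c_1(W)$ is integral on $|W|$. Let $\Omega^W=\sum_\beta Q^\beta GW^W_\beta$ be the $(T\times\C^*)$-equivariant theory of $W$, specialized at
\begin{equation}\label{spec}
\lambda=1,\qquad Q^\beta=\eps^{\omega\cdot\beta}\,w^{-b\,c_1(W)\cdot\beta}\,\zeta^{h\cdot\beta}.
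\end{equation}
We write $H$ for its underlying module.

\begin{lemma}\label{disc}
The theory $\Omega^W$ is defined over $\O_0$.
\end{lemma}

\pf
The evaluation maps are proper. So, once an index is raised, each entry of $(GW^W_\beta)_{g,n}$ in homogeneous bases is a polynomial in $\lambda$ and $t$. It is homogeneous of degree $d-c_1(W)\cdot\beta$, where $d$ does not depend on $\beta$. It therefore vanishes unless $c_1(W)\cdot\beta\le d$, and the exponents of $w$ in \eqref{spec} are bounded below. Each power of $\eps$ involves only finitely many $\beta$. \qed

\medskip
Let $o\in U$ be very general, let $\ell=o\times\P^1$, and put $a=\omega\cdot\ell$. Since $c_1(W)\cdot\ell=2$, we have $Q^\ell=q$. Let $p$ be the equivariant class of $0\in\ell$. At $\lambda=1$, the small quantum cohomology of $\ell$ is
\[
QH(\ell)=\O_0[p]/(p^2-p-q).
\]
This is the origin of the curve $B$.

\begin{lemma}\label{rho}
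At $t=\zeta=0$, restriction to $\ell$ is a surjective ring homomorphism $\rho:(H,\star)\to QH(\ell)$.
\end{lemma}

\pf
Consider a genus 0 stable map which is contracted in $Z$ and meets $\ell$. A component which meets $\ell$ maps rationally to $U$. If that map were not constant, it would give a rational curve through $o$ in a fiber of $|Y|\to Z$. So the component lies in $\ell$. By connectedness, the whole image does.

Near such maps the moduli space is $U\times\M_{0,3}(\P^1,d)$, and is unobstructed. Base change to the preimage of $\ell$ under the third evaluation map gives $\rho(a_1\star a_2)=\rho(a_1)\star\rho(a_2)$. Finally, $\rho[\X]=p$. \qed

\begin{prop}\label{ends}
Over $\O_\partial$ we have
\[
\Omega^W=R\cdot\big(\Omega^\X\oplus\Omega^Y\oplus\Omega^{\mathrm{mid}}\big),
\]
where $\Omega^\X$ and $\Omega^Y$ are Gromov-Witten theories of $\X$ and $Y$. Let $e_\X,e_Y\in H$ be the idempotents of the first two summands. At $t=\zeta=0$:
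\begin{enumerate}
\item[(i)] $\rho(e_\X)\equiv p$ and $\rho(e_Y)\equiv1-p$ modulo $\eps$;
\item[(ii)] the $\X$-component of $R(0)^{-1}$ maps $\ker\rho$ into $\mathfrak p_\X$, and likewise for $Y$.
\end{enumerate}
\end{prop}

\pf
\emph{Step 1: localization.} Let $F=W^{\C^*}$, with normal bundle $\nu$. Let $\Theta$ be the theory of $F$ twisted by $e(R\pi_*\mathrm{ev}^*\nu)^{-1}$. Since $\lambda=1$ and $t$ is formal, Euler classes of bundles with non-zero $\C^*$-weights are invertible, and restriction $H\to H_F$ is an isomorphism. We compute $\Omega^W$ by virtual localization for $\C^*$ \cite{GP,Liu}.

On the domain of a fixed stable map, a finite cover of $\C^*$ acts. It acts trivially on each component which survives in $\M_{g,n}$, so these components map to $F$. Call a connected component of the preimage of $F$ a \emph{core} if it contains a surviving component. The rest of the curve is contracted by stabilization. It consists of rational trees of three kinds:
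\begin{itemize}
\item tails, attached to a core at one node and carrying no marking;
\item legs, attached at one node and carrying one marking;
\item bridges, attached at two nodes and carrying no marking.
\end{itemize}
The cores, bridges and markings form a stable graph.

At each attaching node, the branch on the tree does not map into $F$, so its tangent weight is non-zero. The node therefore persists under fixed deformations. Up to the automorphisms of the graph and the permutations of the tails, the fixed locus is a union of fiber products over the inertia stack of $F$. The factors are spaces of stable maps to $F$, one for each core, and open and closed parts of $\M_{0,1}(W,\beta)^{\C^*}$ or $\M_{0,2}(W,\beta)^{\C^*}$, one for each tree.

By the normalization sequence, the fixed obstruction theory is that of the fiber product, and the inverse Euler class of the virtual normal bundle factors. Each tree contributes its own inverse Euler class, and each core contributes $e(R\pi_*\mathrm{ev}^*\nu)^{-1}$. Each node contributes
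\[
\frac{e(\nu^{\mathrm{inv}})}{-\psi-\psi'}
\]
times a constant depending only on its sector. Here $\nu^{\mathrm{inv}}$ is the part of $\nu$ fixed by the monodromy, $\psi$ belongs to the core, and $\psi'$ to the tree. As $\psi'$ has non-zero weight, the fraction is a power series in $\psi$.

Integrate over the trees and sum over their degrees. We obtain a sum over stable graphs. Its vertices are the twisted descendent classes $\langle\cdots\rangle^{\bt}$ of $F$, in the notation of Lemma~\ref{vertex}, where $\bt(z)$ is the sum over tails. Its legs carry an operator $H\to H_F[[z]]$, and its edges carry a bivector. Every tree has positive degree, so $\bt\equiv0$ modulo $\eps$, and the leg operator is restriction modulo $\eps$. Lemmas~\ref{vertex} and~\ref{recog} now give
\begin{equation}\label{step1}
\Omega^W=R_1\cdot\Theta[x_1][\tau_1],\qquad x_1\equiv\tau_1\equiv0\pmod\eps .
\end{equation}
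The theory $\Theta[x_1][\tau_1]$ is a direct sum over the components of $F$. Modulo $\eps$, the idempotent of a component is the class restricting to 1 on it and to 0 on the others. This gives (i).

\medskip
\emph{Step 2: removing the twist.} On $\X$ and $Y$, the weight of $\nu$ is $u=\pm1$. The twisting class is
\[
u^{\nu\cdot\beta+g-1}\,c_u,\qquad c_u=\exp\sum_{k\ge1}(-u)^k(k-1)!\,\ch_k(R\pi_*\mathrm{ev}^*\nu),
\]
where $\ch_k$ is $T$-equivariant. The first factor accounts for the sign in \eqref{gw} and, after a scalar change of frame, for $\kappa=\sqrt u$. To treat $c_u$, regard $u$, the Novikov variables, and the coordinates of the shift $x_1$ as formal variables, with $\deg u=-1$.

We use the Grothendieck-Riemann-Roch formula of \cite{CG,Ts}. Put
\[
P_k(z)=\sum_{m=0}^{k+1}\frac{B_m}{m!}\ch_{k+1-m}(\nu)\,z^{m-1},
\]
and let $P_k^+$ be the part with $m\geq2$. Since $\nu$ comes from the coarse space, the formula says that multiplying a descendent class by $\ch_k(R\pi_*\mathrm{ev}^*\nu)$ is the sum of three operations:
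\begin{enumerate}
\item[(a)] add an untwisted marking with insertion $zP_k(z)$, and forget it;
\item[(b)] replace one insertion $a_i(z)$ by $-[P_k(z)a_i(z)]_+$;
\item[(c)] insert a node carrying the diagonal class times
\[
\frac{P_k^+(z)+P_k^+(z')}{z+z'}.
\]
\end{enumerate}

On a boundary stratum, $\ch_k(R\pi_*\mathrm{ev}^*\nu)$ is the sum of its values on the vertices, minus $\ch_k(\nu)$ for each edge. Consider a sum over graphs whose vertices are untwisted descendent classes, with one leg operator, one edge bivector, and one insertion for extra markings. By (a)--(c), multiplying such a sum by $\partial_u\log c_u$ is the same as varying these three data to first order. Solving the resulting linear differential equations in $u$ expresses the $c_u$-twisted classes as such a sum; compare \cite{JPPZ}. Modulo $u$, the leg operator is the identity and the other two data vanish.

Collect the graphs according to their stabilization, summing over tails, legs and bridges as in Step 1. Lemmas~\ref{vertex} and~\ref{recog} show that the $c_u$-twisted theory, shifted by $x_1$, equals
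\[
R_2\cdot\Big(\sum_\beta Q^\beta GW_\beta\Big)[x][\tau_2].
\]

All these series are homogeneous, with $x$ and $\tau_2$ of degree 1 and $R_2$ of degree 0. So in a homogeneous basis, each monomial in the other variables occurs with only one power of $u$. We may therefore set $u=\pm1$ and substitute the values of $Q$ and $x_1$. When $Q$ and $x_1$ vanish, $x$ and $\tau_2$ are divisible by $u$. After the substitution they have degree at least 2 modulo $\eps$. By \eqref{commute}, the translation $\tau_1$ can be moved past $R_2$ and absorbed into $\tau_2$. This gives theories of the form \eqref{gw}.

\medskip
\emph{Step 3: proof of} (ii). By construction, the $\X$-component of $R(0)^{-1}$ is a sum of composites of restriction, multiplication by cohomology classes, and correspondences defined by genus 0 stable maps to $W$. At $\zeta=0$ these maps are contracted in $Z$. As in Lemma~\ref{rho}, any of them which meets $\ell$ lies in $\ell$. So at $t=\zeta=0$, the value at $o\in\X$ of the image of a class depends only on the restriction of the class to $\ell$. The same applies to $Y$. \qed

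\section{Matching the two ends}

We prove Theorem~\ref{main}. Let $\F$ be the fraction field of the domain $QH(\ell)$. By Lemma~\ref{disc}, $\Omega^W$ is defined over $\F$. By Lemma~\ref{rho}, its algebra at $t=\zeta=0$ has an $\F$-valued character $\chi$, obtained by composing $\rho$ with the inclusion $QH(\ell)\subset\F$.

Over the algebraic closure of $\F$, the algebra $H$ has finitely many idempotents, namely the unique lifts of those at $t=\zeta=0$. By Proposition~\ref{split}(ii), there is a smallest idempotent $e$ which splits $\Omega^W$ and satisfies $\chi(e)=1$. It is Galois invariant, so it is defined over $\F$. No new idempotents appear over larger fields. By Proposition~\ref{split}(i), $e$ remains the smallest such idempotent over every extension of $\F$.

By Weierstrass preparation, we can choose the polynomial $f$ in \eqref{curve} to clear the denominators of $e$ at $t=\zeta=0$. Idempotents lift uniquely, so $e$ itself is then defined over $\O_B$. Proposition~\ref{split}(i) gives a decomposition on all of $B$,
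\begin{equation}\label{global}
\Omega^W=R_B\cdot(\Omega\oplus\Omega^\perp),
\end{equation}
in which $\Omega$ is the summand with idempotent $e$.

\medskip
Restrict to $B_+$, where $p\equiv1$ modulo $\eps$. The element $\chi(e_\X)$ is an idempotent congruent to 1 by Proposition~\ref{ends}(i), so it equals 1. Since $e_\X$ splits $\Omega^W$, minimality gives $e\star e_\X=e$. By Proposition~\ref{split}(ii),
\[
\Omega^\X\simeq\Omega\oplus\Omega'\quad\text{on }B_+ .
\]
Minimality of $e$ also shows that $\Omega$ is indecomposable over every extension field.

To see that $\Omega$ is principal, work at $t=\zeta=0$ over the function field of $B_+$. The preimage of $\mathfrak p_\X$ in $H$ is a maximal ideal which does not contain $e_\X$. It contains $\ker\rho$ by Proposition~\ref{ends}(ii). Only two maximal ideals contain $\ker\rho$, one for each root $p$, and the one with $p\equiv0$ contains $e_\X$. So the preimage is $\ker\chi$, which does not contain $e$.

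The same argument on $B_-$, where $1-p\equiv1$, shows that $\Omega$ is the principal summand of $\Omega^Y$.

\medskip
It remains to check flatness. Let $\varphi=1+\delta\,w\partial_w$. By \eqref{spec} and the divisor axiom,
\[
\varphi^*\Omega^W=\Omega^W[-\delta\,b\,c_1(W)].
\]
Apply Lemma~\ref{first} to \eqref{global}. For some $v$ and $v^\perp$, and some $R'\equiv R_B$ modulo $\delta$,
\[
\varphi^*R_B\cdot(\varphi^*\Omega\oplus\varphi^*\Omega^\perp)=R'\cdot\big(\Omega[\delta v]\oplus\Omega^\perp[\delta v^\perp]\big).
\]
The idempotents of these two decompositions agree modulo $\delta$, so they are equal. By Proposition~\ref{split}(iii), $(\varphi^*R_B)^{-1}R'$ is block diagonal. Its first block carries $\Omega[\delta v]$ to $\varphi^*\Omega$. This proves Theorem~\ref{main}. \qed

\medskip
We turn to Theorem~\ref{minimal}. By the Reid-Tai criterion, $|Y|$ has canonical singularities. On a resolution, the canonical class is therefore the sum of a class nef over $Z$ and an effective divisor. It cannot be negative on a rational curve through a very general point of a fiber, so $Y$ is not uniruled over $Z$.

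Set $t=\zeta=0$, and consider a term of the big quantum product $a_1\star a_2$ of $Y$, with curve class $\beta$ and extra insertions $y_1,\dots,y_k$. It has degree
\[
\deg a_1+\deg a_2+K_Y\cdot\beta+\sum_i(\deg y_i-1).
\]
Here $K_Y\cdot\beta\ge0$. The identity class does not contribute as an extra insertion, and every other even homogeneous class has degree at least 1. So the classes of positive degree form a nilpotent ideal of corank 1, and the algebra is local. By \eqref{product}, a translation does not change its isomorphism type, and neither does $\kappa$. Hence $\Omega^Y$ is indecomposable, and $\Omega''=0$. If $\X$ is minimal, the same argument gives $\Omega'=0$. \qed

\medskip
Corollary~\ref{mckay} is the case $Z=\C^N/G$.

\section{Consequences over $\C$}

\subsection{Proof of Corollary~\ref{conseq}}\label{sec:cor}
Shifts, translations and the action of $R$ preserve tautological classes. So in case (i), $\Omega$ is tautological on $B_+$. By injectivity of restriction it is tautological on $B$, and hence so is $\Omega^Y$.

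Undoing $\kappa$, $\tau$ and $x$, we find that $\sum Q^\beta GW^Y_\beta$ is tautological. By the divisor axiom, so is $\sum P(\beta)Q^\beta GW^Y_\beta$ for every polynomial function $P$ of $\beta$. Each power of $\eps$ involves finitely many $\beta$, and polynomials separate them. This proves (i).

For (ii), let $\Delta(x,t)$ be the discriminant of the big quantum product of $[\C^N/G]$. It is homogeneous. We have $\Delta(0,t)\neq0$, because the orbifold cohomology ring becomes the center of the group algebra over the algebraic closure of $\C(t)$. Modulo $\eps$, the shift in \eqref{gw} has degree at least 2, so substituting it only adds terms of higher order in $t$ to $\Delta(0,t)$. Thus the algebra of $\Omega^\X$ has non-zero discriminant. So does its factor $\Omega$, first on $B_+$, then on $B$, and then on $B_-$. \qed

\subsection{Proof of Proposition~\ref{duval}}
Both $\X=[\C^2/G]$ and $Y$ are minimal, and we may set $\zeta=0$. In each case the cohomology is $\C[t]\otimes(\C1\oplus V)$, where $V$ is spanned by the twisted sectors or by the exceptional curves. The pairing is constant on $V$, and
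\[
\eta(1,1)=\frac1{|G|t^2},\qquad\eta(1,V)=0 .
\]
The terms of the potential involving 1 are determined by $\eta$. The remaining part is $t\Phi$, for a series $\Phi$ on $V$. By \cite{BGh}, the tensor of third derivatives for $Y$ is
\begin{equation}\label{roots}
\Phi_Y^{(3)}=\text{constant}+2\sum_{\beta}\frac{Q^\beta}{1-Q^\beta}\,\beta^{\otimes3},
\end{equation}
where $\beta$ runs over the positive roots and the divisor variables are absorbed into $Q$.

We first extract the derivatives of $\Phi$ in a way that is invariant under $\simeq$. Take a theory over a field which is equivalent to a Gromov-Witten theory of $\X$ or $Y$. Let $H_c\subset H$ be the lattice dual to $H$; in the original frame it is spanned by $t^2\cdot1$ and $V$. Every $R$ preserves it, and $H_c/(H_c\cap tH)$ is $V$ with its pairing. We claim that for some scalar $k\ne0$ and all $a_i\in H_c$,
\begin{equation}\label{jets}
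\int_{\M_{0,m}}\Omega_{0,m}(a_1,\dots,a_m)\equiv t\,k^{m-2}\,\Phi^{(m)}(a_1,\dots,a_m)\pmod{t^2},
\end{equation}
where $\Phi^{(m)}$ is evaluated at the base point modulo $t$.

Let $H^\flat$ be spanned by $t\cdot1$ and $V$. Before any translation, homogeneity shows that on $H^\flat$ the degree $j$ part of $\Omega_{0,m}$ is divisible by $t^{m-2-j}$. So $\Omega_{0,m}$ is divisible by $t$, and modulo $t^2$ only its top degree part survives. We follow this through the three operations.
\begin{itemize}
\item The factor $\kappa$ and the component of $\tau$ along 1 multiply $\Omega_{0,m}$ by a class whose constant term is $k^{m-2}$ modulo $t$.
\item Each insertion of the component of $\tau$ along $V$ costs a further power of $t$.
\item The edge bivector of $R$ lies in $H_c\otimes H$ and in $H\otimes H_c$, hence in $H^\flat\otimes H^\flat$. So trees with more than one vertex vanish modulo $t^2$, as do terms with a positive power of $\psi$ on a leg.
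\end{itemize}
This proves \eqref{jets}. By \eqref{product}, the unit of the algebra has norm $1/(k^2|G|t^2)$ to leading order, so $k^2$ is also an invariant.

Apply this to $\Omega$, and embed the function fields of $B_+$ and $B_-$ in a common extension $\mathbb{E}$ of $\F$. We obtain an isometry $J$ over $\mathbb E$, and a value of $Q$ in $\mathbb E$ away from the poles of \eqref{roots}, such that
\begin{equation}\label{system}
\Phi_\X^{(m)}(x)=J^*\Phi_Y^{(m)}(Q)\qquad\text{for all }m\ge3
\end{equation}
at the base point $x=x_+$. A sign in $k$ is absorbed by $J$. By Taylor's formula, \eqref{system} also holds at $x_++v$ for formal $v$, with $Qe^{Jv}$ in place of $Q$.

The substitution $x\mapsto x_++v$ is injective on $\C[[x]]$, since $x_+\equiv0$ modulo $\eps$. Regard \eqref{system} as a system of algebraic equations for $(Q,J)$ over the fraction field of $\C[[x]]$. It has a solution in an extension field, hence one in the algebraic closure.

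Differentiate this solution in a direction $\xi\in V$, and compare with \eqref{system} for $m+1$. We find that the affine vector field
\[
\Xi(y)=(\partial_\xi\log Q-J\xi)+(\partial_\xi J)J^{-1}y
\]
preserves the tensor $\Phi_Y^{(3)}(Qe^{y})$. By \eqref{roots}, the Lie derivative has a double pole along $Q^\beta e^{\beta\cdot y}=1$, with coefficient a non-zero multiple of $\beta\cdot\Xi(y)$. The coordinates $y_i$ and their exponentials are algebraically independent, so $\beta\cdot\Xi=0$ for every root. Hence $\Xi=0$.

Therefore $J$ has complex entries, and $Q=Q_0e^{Jx}$ with $Q_0$ complex. No $Q_0^\beta$ equals 1, because $\Phi_\X^{(3)}$ is a power series. The case $m=3$ of \eqref{system} is the Proposition. \qed

\appendix
\section{Graph sums and splittings}

\subsection{}
Let $\Omega'$ be a theory on $(H',\eta')$. Take $L\in\operatorname{Hom}(H,H')[[z]]$ and a symmetric series $E(z,z')$ of bivectors on $H'$. Their \emph{graph sum} is
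\[
\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\,\xi_{\Gamma*}\prod_{v}\Omega'_{g_v,n_v},
\]
where $\Gamma$ runs over stable graphs and $\xi_\Gamma$ is the gluing map. The $i$th leg carries $L(\psi_i)a_i$, and each edge carries $E(\psi,\psi')$.

An isomorphism $R\in\operatorname{Hom}(H',H)[[z]]$ is \emph{symplectic} if $\eta(R(z)a_1,R(-z)a_2)=\eta'(a_1,a_2)$. Then $R\cdot\Omega'$ is the graph sum with $L=R^{-1}$ and
\begin{equation}\label{edge}
(z+z')\,E(z,z')=\eta'^{-1}-\big(L(z)\otimes L(z')\big)\eta^{-1}.
\end{equation}
This defines an action on cohomological field theories \cite{Giv,Tel,PPZ}, and $R(0)$ is an isomorphism of algebras. The action creates no denominators in the genus 0 operations. Indeed, in a tree rooted at the output, an edge acts by the operator $(\Id-R^{-1}(\psi)R(-\psi'))/(\psi+\psi')$.

Let $\tau=\tau_{(1)}z+\cdots$ and $\tau'$ be translations for which the sums below converge. A rational component with $j$ insertions of $\tau$ and at most two other special points has at most $j-1$ moduli, so it contributes zero. As in \cite{PPZ}, it follows that
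\begin{equation}\label{commute}
\Omega[\tau][\tau']=\Omega[\tau+\tau'],\qquad(R\cdot\Omega)[\tau]=R\cdot\big(\Omega[R^{-1}\tau]\big).
\end{equation}
Since $\int_{\M_{0,3+k}}\psi_4\cdots\psi_{3+k}=k!$, the product of $\Omega[\tau]$ is
\begin{equation}\label{product}
a_1\star a_2\star(1-\tau_{(1)})^{-1}.
\end{equation}

\subsection{}
The next lemma spares us the computation of edge terms.

\begin{lemma}\label{recog}
Let $\Omega$ be a theory which satisfies the unit axiom. If $\Omega$ is a graph sum over a theory $\Omega'$ with $L$ invertible, then $L^{-1}$ is symplectic and $\Omega=L^{-1}\cdot\Omega'$.
\end{lemma}

\pf
Pull the graph sum back to a boundary divisor $\M_{0,n}\times\M_{0,n}$. A tree which contains the corresponding edge acquires the excess class $-\psi-\psi'$. For every other tree meeting the divisor, the splitting axiom of $\Omega'$ applies at one vertex. The result is the product of two graph sums, joined by the bivector $\eta'^{-1}-(\psi+\psi')E$.

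The splitting axiom of $\Omega$ gives the same product, joined by $(L\otimes L)\eta^{-1}$. Write the difference of the two bivectors as $(L\otimes L)\Upsilon(\psi,\psi')$. Then $\Omega_{0,n}\otimes\Omega_{0,n}$ vanishes on $\Upsilon$, whatever the other insertions are. Take these to be $(a_1,1,\dots,1)$ and $(a_2,1,\dots,1)$. By the unit axiom, the contraction of $\Upsilon(\psi,\psi')$ with $a_1\otimes a_2$ vanishes on $\M_{0,n}\times\M_{0,n}$ for every $n$. Since $\psi^{n-3}\neq0$, we get $\Upsilon=0$. This is \eqref{edge}, and setting $z'=-z$ shows that $L^{-1}$ is symplectic. \qed

\begin{lemma}\label{first}
Let $\Omega=R\cdot\Omega'$ satisfy the unit axiom, and let $v\in H$ be even. Then $\Omega[\delta v]=R'\cdot\Omega'[\delta R^{-1}v]$ for some $R'\equiv R$ modulo $\delta$.
\end{lemma}

\pf
Forget the marking which carries $v$ in the graph sum for $\Omega$. If its vertex becomes unstable, the term changes one leg or one edge. If its vertex remains stable, use $\psi_i^k=\pi^*\psi_i^k+D_i\,\pi^*\psi_i^{k-1}$ at each other flag $i$, where $D_i$ is the divisor on which the two points meet. The pulled back terms give the vertex $\Omega'[\delta R^{-1}v]$. By the splitting axiom, each $D_i$ term changes the leg or edge at $i$. So $\Omega[\delta v]$ is a graph sum over $\Omega'[\delta R^{-1}v]$. Shifts preserve the unit axiom, and Lemma~\ref{recog} applies. \qed

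\subsection{}
Let $\Theta$ be the Gromov-Witten theory of a stack $F$ as in Section~3, possibly twisted. Suppose the coefficient ring is complete for $t$, and for an ideal $\mathfrak m$ containing $Q^\beta$ for all $\beta\neq0$. For even $\bt\in\mathfrak mH_F[[z]]$, define
\[
\langle a_1,\dots,a_n\rangle^{\bt}_g\in H^*(\M_{g,n})
\]
as follows. On $\M_{g,n+k}(F,\beta)$, insert the descendents $a_i(\psi_i)$ at the first $n$ markings and $\bt(\psi)$ at the others. Push forward to $\M_{g,n}$, and sum with weights $Q^\beta/k!$.

\begin{lemma}\label{vertex}
There are a shift $x$ and a translation $\tau$, both zero modulo $\mathfrak m$, and an operator $S$ on $H_F[[z]]$, the identity modulo $\mathfrak m$, such that
\[
\langle a_1,\dots,a_n\rangle^{\bt}_g=\Theta[x][\tau]_{g,n}\big((Sa_1)(\psi_1),\dots,(Sa_n)(\psi_n)\big).
\]
\end{lemma}

\pf
First let $\bt=x$ be constant. The difference between $\psi_i$ and its pull-back from $\M_{g,n}$ is the virtual divisor on which the component carrying marking $i$ is contracted by stabilization. Repeated use of the splitting axiom gives the formula with $\tau=0$ and $Sa=[S_x(z)a(z)]_+$, where
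\[
\eta(S_xa_1,a_2)=\eta(a_1,a_2)+\sum_{\beta,k}\frac{Q^\beta}{k!}\Big\langle\frac{a_1}{z-\psi},a_2,x,\dots,x\Big\rangle_{0,k+2,\beta}.
\]
This is the comparison of Kontsevich and Manin \cite{KM}; see also \cite[Appendix~2]{CG}. The product $S_xa$ converges, since by dimension the coefficient of $z^{-j}$ in $S_x$ tends to zero $(\mathfrak m,t)$-adically.

In general, write $\bt=x+(\bt-x)$ and apply the constant case on $\M_{g,n+k}$, with $k$ insertions of $\bt-x$. These become insertions of
\[
\tau=[S_x(\bt-x)]_+ .
\]
The equation $\tau(0)=0$ has a unique solution $x\in\mathfrak mH_F$, by successive approximation. The first $n$ cotangent classes differ from their pull-backs from $\M_{g,n}$ only on strata with a rational component carrying $j\geq1$ insertions of $\tau$ and two other special points. These contribute zero. \qed

\subsection{}
An idempotent $e$ of $(H,\star)$ \emph{splits} $\Omega$ if $\Omega=R\cdot(\Omega^1\oplus\Omega^0)$, where $R(0)$ identifies the two summands with $eH$ and $(1-e)H$. We may then assume $R(0)=\Id$.

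\begin{prop}\label{split}
Let $\Omega$ be a theory over $\O$, and let $e$, $e'$ be idempotents.
\begin{enumerate}
\item[(i)] If $e$ splits $\Omega$ over a ring containing $\O$, then it splits $\Omega$ over $\O$.
\item[(ii)] If $e$ and $e'$ split $\Omega$, the two decompositions have a common refinement up to equivalence. In particular, $e\star e'$ splits $\Omega$.
\item[(iii)] An equivalence between direct sums is block diagonal if its constant term is.
\end{enumerate}
\end{prop}

\pf
Let $R=\Id+rz^k+\cdots$ be symplectic, with $k\geq1$. Let $e_1$ and $e_2$ be orthogonal idempotents, and let $a_i\in e_iH$. We claim that
\begin{equation}\label{key}
\int_{\M_{0,k+3}}(R\cdot\Omega-\Omega)_{0,k+3}(a_1,a_2,e_2,\dots,e_2)=-\eta(ra_1,a_2).
\end{equation}
The space has dimension $k$. So $r$ occurs exactly once, on a leg or on the only edge, and the vertices carry the degree 0 part of $\Omega$, which is given by the product $\star$. A vertex with one input in $e_1H$ and another in $e_2H$ vanishes. In a one-edge tree, the first marking shares its vertex with a second marking. Hence the only non-zero term has $r$ on the first leg. It gives \eqref{key}, since $\int\psi_1^k=1$.

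(i) Over the larger ring, factor the given matrix, order by order, as
\[
\exp(r_1z)\exp(r_2z^2)\cdots D(z),
\]
with symplectic factors, each $r_k$ off-diagonal, and $D$ block diagonal. Put
\[
\Omega^{(k)}=\exp(-r_{k-1}z^{k-1})\cdots\exp(-r_1z)\cdot\Omega .
\]
This theory is obtained from a direct sum by a matrix $\Id+r_kz^k+\cdots$. For $\{e_1,e_2\}=\{e,1-e\}$, formula \eqref{key} gives
\[
\eta(r_ka_1,a_2)=-\int_{\M_{0,k+3}}\Omega^{(k)}_{0,k+3}(a_1,a_2,e_2,\dots,e_2).
\]
By induction, every $r_k$ is defined over $\Oh$, without denominators in $t$. So the limit of the $\Omega^{(k)}$ is defined over $\O$. It is a direct sum in all genera, because it is one over the larger ring.

(ii) The two idempotents cut $H$ into four blocks $H_{ij}$. We are given theories $\Omega^{\mathrm I}$ and $\Omega^{\mathrm{II}}=R\cdot\Omega^{\mathrm I}$, where $\Omega^{\mathrm I}$ is a direct sum for the index $i$ and $\Omega^{\mathrm{II}}$ for the index $j$. Suppose $R=\Id+rz^k+\cdots$. Both theories vanish on inputs from two blocks which differ in both indices. By \eqref{key}, $r$ has no component between such blocks.

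So $r=r'+r''$, where $r'$ is the part which preserves $i$, and $r''$ preserves $j$. Replace $\Omega^{\mathrm I}$ by $\exp(r'z^k)\cdot\Omega^{\mathrm I}$, and $\Omega^{\mathrm{II}}$ by $\exp(-r''z^k)\cdot\Omega^{\mathrm{II}}$. This changes their summands only by equivalences, and increases $k$. In the limit the two theories coincide, and are direct sums for both indices.

(iii) Take $e=e'$ in the proof of (ii). Then $r''=0$ at every step, so $R$ is a product of block diagonal matrices. \qed

\end{document}
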